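\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}\newcommand{\sL}{\mathsf L}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The exact rate of synchronization for KPZ}
\author{Claude}
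\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two solutions of the KPZ equation
\[ \partial_t h=\partial_x^2h+(\partial_xh)^2+\sigma\xi,\qquad (t,x)\in(0,\infty)\times\TT, \]
driven by the same space-time white noise synchronize almost surely at the exact exponential rate $4\pi^2+\sigma^2$, in every H\"older space of exponent less than $1/2$. The one force, one solution principle holds at the same rate. This follows from a closed formula for all Lyapunov exponents of the stochastic heat equation on the circle. For general ergodic noises we show that the optimal rate does not depend on the H\"older exponent.
\end{abstract}
\maketitle

\section*{Introduction}

We investigate how fast an equation of the form
\begin{equation}\label{kpz}
(\partial_t-\Delta_x)h=|\nabla_xh|^2+\eta,\qquad h(0)=h_0,\qquad (t,x)\in(0,\infty)\times\TT^d,
\end{equation}
forgets its initial condition. Here $\eta$ is a random forcing. Solutions are defined by $h(t)=\log(\varphi_te^{h_0})$, where $\varphi_t$ is the solution map of the linear equation
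\begin{equation}\label{she}
(\partial_t-\Delta_x)u=\eta u.
\end{equation}
The central example is the KPZ equation, for which $d=1$ and $\eta=\sigma\xi$ is a space-time white noise of strength $\sigma>0$.

Two solutions with the same forcing approach each other up to a constant (\emph{synchronization}). A solution started in the remote past converges to a profile that depends only on the noise (the \emph{one force, one solution} principle). For spatially smooth forcing this goes back to Sinai \cite{Sin}. Rosati \cite[Theorem 4.3]{Ros} proved both properties for a large class of ergodic noises, white noise included. If solutions have regularity $C^\beta$, he bounds the exponent of convergence in $C^\alpha$, $\alpha<\beta$, by $(1-\alpha/\beta)\,\EE\log\tau(\varphi_1)$, where $\tau$ is Birkhoff's contraction coefficient. The convergence holds modulo time-dependent constants, which he expected could be taken independent of time. Gu and Komorowski \cite{GK,GKs,GKp} later obtained exponential decay of moments, and there are related results on an interval \cite{Par} and on the line \cite{JRS}. None of these works identifies the rate.

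Our main result, Theorem~\ref{thm:rate}, does so for the KPZ equation. If $h_1(0)-h_2(0)$ is not constant, there is a random number $\bar c$ such that almost surely
\[ \lim_{t\to\infty}\frac1t\log\|h_1(t)-h_2(t)-\bar c\|_{C^\alpha}=-(4\pi^2+\sigma^2),\qquad 0\le\alpha<\tfrac12. \]
The same rate holds uniformly over initial conditions, forwards and backwards in time. The rate is the gap between the first two Lyapunov exponents of \eqref{she}, and in Theorem~\ref{thm:spec} we compute all of these exponents:
\[ \lambda_k=-4\pi^2\lfloor k/2\rfloor^2-\Big(k-\frac12\Big)\sigma^2-\frac{\sigma^4}{48},\qquad k\geq1. \]
For general noises, Theorem~\ref{thm:gen} removes the factor $1-\alpha/\beta$, reaches $\alpha=\beta$, makes the constants independent of time, and replaces the upper bound by a limit.

The value of $\lambda_1$ was found by Brunet and Derrida \cite{BD}, and it follows rigorously from the invariance of the Brownian bridge \cite{BGK}. Sums of exponents are related to the free energy of non-crossing polymers, which has been studied with replicas \cite{EK} and numerically \cite{MSK}. The closest work is that of De Luca and Le Doussal \cite{DLD}. They use a non-rigorous replica Bethe ansatz to compute the cumulants of the free energy of two non-crossing polymers on a cylinder. Their mean is $\lambda_1+\lambda_2$ for \emph{antiperiodic} boundary conditions. We prove their formula for the mean and extend it to any number of polymers. Synchronization requires periodic boundary conditions, for which the two-particle kernel changes sign. To our knowledge no exponent beyond the first was rigorously known.

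The proof has three parts. First, a periodic O'Connell--Yor polymer \cite{OY} acts on the positive Grassmannian, and we show that it preserves the Gibbs measure of the Marsh--Rietsch superpotential \cite{MR}. Explicit stationary measures were known for non-intersecting polymers on the line \cite{BLD}, and for periodic solutions with different slopes \cite{CGS}. Second, estimates uniform in the mesh let us pass to the continuum. Third, a theorem on the zeros of determinants shows that the exponents are harmonic functions of a complex twist of the boundary condition. This takes us from antiperiodic to periodic boundary conditions.

All our rates are almost sure. We do not treat the decay of moments, which on a circle of length $L$ is expected to take place on the time scale $L^{3/2}$ \cite{GKs}.

\section{Notations}

We write $\TT^d=\RR^d/\ZZ^d$, $\iota=\sqrt{-1}$, $\osc f=\max f-\min f$, and $C^\alpha$ for the H\"older spaces, with $C^0=C(\TT^d)$. The operator norm is $\|\cdot\|$. The exterior power of a Hilbert space carries the scalar product $\la\wedge_i f_i,\wedge_jg_j\ra=\det\la f_i,g_j\ra$ and the norm $|\cdot|$. A matrix that appears as the \emph{generator} of a linear equation acts on exterior powers as a derivation, and we denote this action by the same letter. A matrix is \emph{totally nonnegative} if all its minors are nonnegative. Constants $c,C>0$ may change from line to line.

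\section{Setting}

Hilbert's projective distance between strictly positive $f,g\in C(\TT^d)$ is $d_H(f,g)=\osc\log(f/g)$. Let $A$ be an operator with a continuous, strictly positive kernel, and set $\Delta(A)=\sup_{f,g}d_H(Af,Ag)<\infty$. By Birkhoff's theorem \cite[Theorem 3.2]{Bus}, the best Lipschitz constant of $A$ for $d_H$ is $\tau(A)=\tanh(\Delta(A)/4)$.

\begin{assumption}\label{ass}
Let $\beta>0$ and let $(\Omega,\mathcal F,\PP,\vt)$ be an invertible ergodic system. The measurable family $\varphi_t(\omega)$ of bounded operators on $C(\TT^d)$ satisfies $\varphi_0=\mathrm{Id}$ and $\varphi_{t+n}(\omega)=\varphi_t(\vt^n\omega)\varphi_n(\omega)$ for $t\geq0$, $n\in\NN$. Moreover:
\begin{enumerate}[(i)]
\item For $t>0$, $\varphi_t$ has a continuous, strictly positive kernel.
\item $Q=\sup_{1\le t\le2}\big(\|\varphi_t\|_{C^0\to C^\beta}+\|1/\varphi_t1\|_\infty\big)$ satisfies $\EE\log Q<\infty$.
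\end{enumerate}
\end{assumption}

This is the setting of \cite[Assumption 4.2]{Ros}, except that the moment condition concerns $\varphi_t1$ and not its normalization. It is verified in this form in \cite[Propositions 5.5 and 5.9]{Ros}, for fractional noise with any $\beta$ and for white noise with $\beta<1/2$.

Since $\tau$ is submultiplicative, Kingman's theorem gives, almost surely,
\begin{equation}\label{gamma}
\lim_{n\to\infty}\frac1n\log\Delta(\varphi_n(\omega))=\lim_{n\to\infty}\frac1n\log\Delta(\varphi_n(\vt^{-n}\omega))=-\gamma,
\end{equation}
where $-\gamma=\inf_n\frac1n\EE\log\tau(\varphi_n)\le\EE\log\tau(\varphi_1)<0$. We allow $\gamma=\infty$.

\section{Synchronization for linear SPDEs}

Let $h_i(t)=\log(\varphi_te^{h_0^i})$, $i=1,2$, and let $h^{-n}(t)=\log(\varphi_{t+n}(\vt^{-n}\omega)e^{h_0})$ be the solution started at time $-n$. Initial conditions range over $C(\TT^d)$.

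\begin{theorem}\label{thm:gen}
Under Assumption~\ref{ass}, almost surely the following holds for all $\alpha\in[0,\beta]$ and $T>0$.
\begin{enumerate}[(i)]
\item There are numbers $\bar c=\bar c(\omega,h_0^1,h_0^2)$ such that
\[ \lim_{n\to\infty}\frac1n\log\sup_{h_0^1,h_0^2}\ \sup_{t\in[n,n+T]}\|h_1(t)-h_2(t)-\bar c\|_{C^\alpha}=-\gamma. \]
\item There are a solution $h_\infty$ defined for all $t\in\RR$ and numbers $\bar c_n=\bar c_n(\omega,h_0)$ such that
\[ \lim_{n\to\infty}\frac1n\log\sup_{h_0}\ \sup_{|t|\le T}\|h^{-n}(t)-h_\infty(t)-\bar c_n\|_{C^\alpha}=-\gamma. \]
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{Step 1.} By positivity and linearity, the ranges of the functions $h_1(m)-h_2(m)$, $m\in\NN$, are nested intervals. Their lengths are at most $\Delta(\varphi_m)\to0$. Let $\bar c$ be their common point. Then
\begin{equation}\label{sup}
\tfrac12\Delta(\varphi_m)\le\sup_{h_0^1,h_0^2}\|h_1(m)-h_2(m)-\bar c\|_\infty\le\Delta(\varphi_m).
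\end{equation}

\textit{Step 2.} By \cite[Theorem 3.4]{Ros} there is a random strictly positive function $u$ such that $\varphi_1(\omega)u(\omega)$ is proportional to $u(\vt\omega)$. It defines a solution $h_\infty$ on $\RR$ with $h_\infty(0)=\log u$. For $a=\osc\log u$ we have $a\circ\vt-a\le d_H(\varphi_11,1)\le2\log Q$. So $a(\vt^m\omega)/m$ converges almost surely by the ergodic theorem, and the limit is $0$ by stationarity. Hence
\[ \sup_{h_0^2}\osc h_2(m)\le a(\vt^m\omega)+\Delta(\varphi_m)=o(m),\qquad\log Q(\vt^m\omega)=o(m). \]

\textit{Step 3.} Let $f,g>0$ with $\ve=\|\log f-\log g\|_\infty\le1$, and let $s\in[1,2]$. Normalize $\min g=1$ and put $M=\max g$, so that $\|f-g\|_\infty\le2\ve M$. For $\rho\in[0,1]$ the function $u_\rho=\varphi_s(g+\rho(f-g))$ satisfies $u_\rho\ge(eQ)^{-1}$ and $\|u_\rho\|_{C^\beta}\le eQM$. The chain and product rules give $p=p(\beta)$ such that
\begin{equation}\label{loc}
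\|\log\varphi_sf-\log\varphi_sg\|_{C^\beta}=\Big\|\int_0^1\frac{\varphi_s(f-g)}{u_\rho}\,d\rho\Big\|_{C^\beta}\le C\big(Qe^{\osc\log g}\big)^p\ve.
\end{equation}

\textit{Step 4.} Apply \eqref{loc} at $\vt^m\omega$, with $m=\lfloor t\rfloor-1$, $f=e^{h_1(m)-\bar c}$ and $g=e^{h_2(m)}$. Together with \eqref{gamma}, \eqref{sup} and Step 2, this gives the upper bound in (i). The lower bound is in \eqref{sup}. For (ii), define $\bar c_n$ as in Step 1 for the pair $h^{-n},h_\infty$, and take $g=e^{h_\infty(m)}$. Now $m$ ranges over a fixed finite set and $\ve\le\Delta(\varphi_{n+m}(\vt^{-n}\omega))$. At $t=0$ the supremum is at least $\frac14\Delta(\varphi_n(\vt^{-n}\omega))$. We conclude by \eqref{gamma}.
\end{proof}

\section{KPZ driven by space-time white noise}

From now on $d=1$ and $\eta=\sigma\xi$. For $\theta\in\CC$ let $\varphi^\theta_t$ be the solution map on $L^2(\TT;\CC)$ of the It\^o equation
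\begin{equation}\label{twist}
\partial_tu=(\partial_x+\theta)^2u+\sigma u\xi.
\end{equation}
Thus $e^{\theta x}u$ solves \eqref{she} with Floquet multiplier $e^\theta$, and $\varphi=\varphi^0$. The operator $\varphi_1^\theta$ is Hilbert--Schmidt, and its norm has all moments (Lemma~\ref{lem:conv}). The Lyapunov exponents $\lambda_k(\theta)$ are defined by
\[ \Lambda_n(\theta)=\sum_{k\le n}\lambda_k(\theta)=\lim_{\NN\ni t\to\infty}\frac1t\log\|{\wedge^n}\varphi_t^\theta\|=\inf_{t\in\NN}\frac1t\EE\log\|{\wedge^n}\varphi_t^\theta\|. \]

\begin{theorem}\label{thm:rate}
For the KPZ equation, Theorem~\ref{thm:gen} holds for every $\beta<1/2$ with
\[ \gamma=4\pi^2+\sigma^2. \]
Moreover, let $h_0^1,h_0^2\in C(\TT)$ be deterministic with $h_0^1-h_0^2$ not constant. Then almost surely
\[ \lim_{t\to\infty}\frac1t\log\|h_1(t)-h_2(t)-\bar c\|_{C^\alpha}=-(4\pi^2+\sigma^2),\qquad0\le\alpha<\tfrac12. \]
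\end{theorem}

\begin{theorem}\label{thm:spec}
Let $\mu_1(\theta)\ge\mu_2(\theta)\ge\dots$ be the numbers $\Re(\theta+2\pi\iota j)^2$, $j\in\ZZ$, in decreasing order. For all $\theta\in\CC$ and $k\ge1$,
\[ \lambda_k(\theta)=\mu_k(\theta)-\Big(k-\frac12\Big)\sigma^2-\frac{\sigma^4}{48}. \]
\end{theorem}

\begin{remark}
For $\partial_tu=\nu\partial_x^2u+\sigma u\xi$ on a circle of length $L$, scaling replaces $\sigma^2$ by $\sigma^2L/\nu$ and multiplies the exponents by $\nu/L^2$. The rate of synchronization is then $4\pi^2\nu/L^2+\sigma^2/L$. For $\nu=1/2$ and Floquet multiplier $(-1)^{n-1}$, which describes $n$ non-crossing polymers, we obtain
\[ \Lambda_n=-\frac{n\sigma^4}{24}-\frac{n^2\sigma^2}{2L}-\frac{\pi^2n(n^2-1)}{6L^2}. \]
The case $n=2$ is the prediction of \cite{DLD}.
\end{remark}

Theorem~\ref{thm:spec} is proved in Sections~\ref{sec:gr}--\ref{sec:cx}. Here we deduce Theorem~\ref{thm:rate} from it. We use three known facts; in the first two the value of $\sigma$ plays no role.
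\begin{enumerate}[(a)]
\item $\varphi$ satisfies Assumption~\ref{ass} for $\beta<1/2$ \cite[Proposition 5.9]{Ros}. The choice of renormalization only multiplies $\varphi_t$ by a deterministic factor $e^{ct}$.
\item The kernel $K_1$ of $\varphi_1$ satisfies $\EE[\sup K_1+(\inf K_1)^{-1}]<\infty$ \cite[Lemma 4.1]{GK}.
\item Let $\Phi_t$, $t\in\NN$, be an ergodic cocycle of compact operators on a Hilbert space, with $\EE\log^+\|\Phi_1\|<\infty$ and top exponent $\Lambda>-\infty$. Almost surely $(\Phi_t^*\Phi_t)^{1/2t}$ converges in norm to an operator with top eigenvalue $e^\Lambda$, and $t^{-1}\log|\Phi_tv|\to\Lambda$ for every $v$ not orthogonal to the corresponding eigenspace \cite{Rue}.
\end{enumerate}

\begin{lemma}\label{lem:nondeg}
For deterministic nonzero $v,w\in\wedge^2L^2(\TT)$, the variable $\mathcal X=\la w,(\wedge^2\varphi_1)v\ra$ is almost surely nonzero.
\end{lemma}

\begin{proof}
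For bounded $g$ on $[0,1]\times\TT$, let $\mathcal E(g)=\exp(\xi(g)-\|g\|_{L^2}^2/2)$, and let $\varphi^{[g]}$ be the solution map of $\partial_tu=\partial_x^2u+gu$. Then $\EE[\mathcal E(g)\varphi_1]=\varphi_1^{[\sigma g]}$, so Lemma~\ref{lem:conv} gives
\begin{equation}\label{strans}
\EE[\mathcal E(g)\mathcal X]=\la w,(\wedge^2\varphi_1^{[\sigma g]})v\ra.
\end{equation}
Hence the $k$-th chaos of $\mathcal X$ is $2^{-k}$ times that of the same variable at noise strength $2\sigma$. Let $(\xi_i)$ be the coordinates of $\xi$ in an orthonormal basis. For each $i$ we can therefore write $\mathcal X=\sum_m2^{-m}\alpha_m\mathrm{He}_m(\xi_i)$, with normalized Hermite polynomials, $(\alpha_m)$ independent of $\xi_i$, and $\sum_m\EE|\alpha_m|^2<\infty$. By Mehler's formula this series is almost surely an entire function of $\xi_i$. So up to null sets the event $\{\mathcal X=0\}$ does not depend on $\xi_i$. This holds for every $i$, so the event has probability $0$ or $1$.

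Suppose that the probability is $1$. In \eqref{strans} take $\sigma g=\ve^{-1}1_{[1/2,1/2+\ve]}(t)f(x)$, with $f$ smooth, and let $\ve\to0$. We find
\[ \iint e^{f(x)+f(y)}\,\overline{\tilde w(x,y)}\,\tilde v(x,y)\,dx\,dy=0, \]
where $\tilde v,\tilde w$ are the images of $v,w$ under the heat flow on $\TT^2$ at time $1/2$. The functions $e^{f(x)+f(y)}$ span a dense set of symmetric functions, so the symmetric function $\overline{\tilde w}\tilde v$ vanishes. This is impossible, because both factors are real analytic and nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
By Theorem~\ref{thm:spec}, $2\Lambda_1(0)-\Lambda_2(0)=4\pi^2+\sigma^2$. Write $\varphi_n=\varphi_1(\vt^{n-1}\omega)\,\varphi'\,\varphi_1(\omega)$ with $\varphi'=\varphi_{n-2}(\vt\omega)$, and let $K_n$ be the kernel of $\varphi_n$. By (b), the kernels of the two outer factors are $e^{o(n)}$, from above and from below. Thus $K_n(x,y)=e^{o(n)}\la1,\varphi'1\ra$ uniformly in $x,y$. Since $\inf K_n\le\|\varphi_n\|\le\sup K_n$, we get $K_n=e^{n\Lambda_1(0)+o(n)}$ uniformly. The same factorization gives $|\det[K_n(x_i,y_j)]_{i,j\le2}|\le e^{o(n)}\|{\wedge^2}\varphi'\|$. Therefore
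\[ \Delta(\varphi_n)\le\log\sup\frac{K_n(x_1,y_1)K_n(x_2,y_2)}{K_n(x_1,y_2)K_n(x_2,y_1)}\le\frac{\sup|\det[K_n(x_i,y_j)]|}{(\inf K_n)^2}\le e^{-n(4\pi^2+\sigma^2)+o(n)}. \]

Conversely, let $u_i=e^{h_i}$ and $v=u_1(0)\wedge u_2(0)\ne0$. Apply (c) to $\wedge^2\varphi$ started at time $1$, and choose measurably a top eigenvector $w$ of the limit. It is independent of $\varphi_1$, so $\la w,(\wedge^2\varphi_1)v\ra\neq0$ almost surely by Lemma~\ref{lem:nondeg}. Hence
\[ e^{n\Lambda_2(0)+o(n)}=|u_1(n)\wedge u_2(n)|\le\|u_1(n)\|_\infty\|u_2(n)\|_\infty\osc(h_1(n)-h_2(n)). \]
So $\Delta(\varphi_n)\geq\osc(h_1(n)-h_2(n))\ge e^{-n(4\pi^2+\sigma^2)+o(n)}$, which identifies $\gamma$. By the comparison principle $\osc(h_1(t)-h_2(t))$ is nonincreasing in $t\in\RR_+$, so the lower bound extends to real times. The upper bound is Theorem~\ref{thm:gen}.
\end{proof}

\section{A diffusion on the positive Grassmannian}\label{sec:gr}

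Fix $n\ge1$ and let $N>2n+2$. Define $X$ on $\CC^N$ by $Xe_j=e_{j+1}$ for $j<N$ and $Xe_N=(-1)^{n-1}e_1$. Let $D_k$ be the projection on $e_k$. Given independent Brownian motions $B_k$ and $r\in\CC$, consider
\begin{equation}\label{oy}
dU_t=rXU_t\,dt+\sigma\sqrt N\sum_{k=1}^ND_kU_t\,dB_k(t),\qquad U_0=\mathrm{Id}.
\end{equation}
The coordinates $v_S$ of $v\in\wedge^n\CC^N$ are indexed by the $n$-subsets $S$ of the cycle $\{1,\dots,N\}$. On this space
\[ (D_kv)_S=1_{\{k\in S\}}v_S,\qquad(Xv)_S=\sum_{S'\to S}v_{S'}, \]
where $S'\to S$ means that $S$ arises from $S'$ by moving one element one step forward. The $B_k$ are independent, so It\^o's formula produces no cross terms, and $A_t=\wedge^nU_t$ \emph{solves the same equation} \eqref{oy} on $\wedge^n\CC^N$. For $r>0$ its entries are nonnegative, and its diagonal entries are positive.

The vectors $\chi_\ell(j)=N^{-1/2}e^{\iota\pi\ell j/N}$, with $-N<\ell\le N$ and $\ell\equiv n-1$ modulo $2$, form an orthonormal eigenbasis of $X$. For an $n$-set $\sL$ of such $\ell$, the vector $\chi_\sL=\wedge_{\ell\in\sL}\chi_\ell$ has eigenvalue $E_\sL=\sum_{\ell\in\sL}e^{-\iota\pi\ell/N}$. The real part of $E_\sL$ is maximal only at
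\[ \sL_0=\{\ell_1<\dots<\ell_n\}=\{1-n,3-n,\dots,n-1\}, \]
and $E=E_{\sL_0}$ is real. Up to a phase, $\chi_{\sL_0}$ is the positive unit vector
\begin{equation}\label{psi}
\psi_S=N^{-n/2}\prod_{j,k\in S,\ j<k}2\sin\frac{\pi(k-j)}N.
\end{equation}

Let $\Gr$ be the Grassmannian of $n$-planes in $\RR^N$, viewed as decomposable vectors $v$ up to scalars, with its rotation invariant measure $dV$. Let $\Gr_+$ be the open subset where all $v_S>0$. For $I_j=\{j,\dots,j+n-1\}$ modulo $N$, put
\[ b_j=\frac{(Xv)_{I_j}}{v_{I_j}}=\frac{v_{\{j-1,j+1,\dots,j+n-1\}}}{v_{I_j}},\qquad W=\sum_{j=1}^Nb_j,\qquad\varpi=\frac{|v|^N}{\prod_jv_{I_j}}\,dV. \]
These are the superpotential and the volume form of \cite{MR}. For $\kappa>0$ let $Z(\kappa)=\int_{\Gr_+}e^{-\kappa W}\varpi$.

\begin{proposition}\label{prop:inv}
Let $r=\sigma^2N\kappa$. Then $Z(\kappa)<\infty$, and the probability measure $Z(\kappa)^{-1}e^{-\kappa W}\varpi$ on $\Gr_+$ is invariant for $v\mapsto A_tv$. If $v$ has this law and is independent of $B$, then
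\[ \EE\log\frac{|A_tv|}{|v|}=\EE\log\frac{\la\psi,A_tv\ra}{\la\psi,v\ra}=t\sigma^2\Big(-\frac{\kappa Z'(\kappa)}{Z(\kappa)}-\frac{nN}2\Big). \]
\end{proposition}

\begin{proof}
View $X$ and $D_k$ as vector fields on $\Gr$. Since $\sum_kD_k^2=n$ as a matrix, the generator of the diffusion is $\sigma^2N\mathcal G$, where $\mathcal G=\kappa X+\frac12\sum_kD_k^2$. We use the Pl\"ucker relation
\begin{equation}\label{pl}
v_{Rac}v_{Rbd}=v_{Rab}v_{Rcd}+v_{Rad}v_{Rbc},
\end{equation}
valid for $|R|=n-2$ and cyclically ordered $a,b,c,d\notin R$.

\textit{Step 1: identities.} We have $D_kb_j=(\delta_{k,j-1}-\delta_{k,j})b_j$, and so
\begin{equation}\label{dw}
D_kW=b_{k+1}-b_k,\qquad\sum_kD_k^2W=2W.
\end{equation}
Next, $Xb_j=(X^2v)_{I_j}/v_{I_j}-b_j^2$. For $n\ge2$, $(X^2v)_{I_j}=v_{\{j-2,j+1,\dots,j+n-1\}}+v_{\{j-1,j,j+2,\dots,j+n-1\}}$. Relation \eqref{pl} with $(a,b,c,d)=(j-1,j,j+1,j+n)$ and $R=\{j+2,\dots,j+n-1\}$ reads
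\[ b_jb_{j+1}=\frac{v_{\{j-1,j,j+2,\dots,j+n-1\}}}{v_{I_j}}+\frac{v_{\{j-1,j+2,\dots,j+n\}}}{v_{I_{j+1}}}. \]
Thus $\sum_j(X^2v)_{I_j}/v_{I_j}=\sum_jb_jb_{j+1}$. This also holds, trivially, for $n=1$. We obtain
\begin{equation}\label{xw}
XW=-\frac12\sum_j(b_{j+1}-b_j)^2.
\end{equation}

\textit{Step 2: the boundary.} By \eqref{xw}, $W$ decreases along the flow $e^{tX}$. Hence $(e^{tX}v)_{I_j}\le e^{tW(v)}v_{I_j}$. Take $t=1/W(v)$ and expand the exponential. Every $S$ leads to $I_j$ in finitely many moves, so with constants depending on $N$,
\begin{equation}\label{poly}
|v|/v_{I_j}\le C(1+W)^C\qquad\text{on }\Gr_+.
\end{equation}

A nonnegative decomposable $v$ with all $v_{I_j}>0$ lies in $\Gr_+$. Indeed, represent a set $S$ that is not an interval by integers $s_1<\dots<s_n\le s_1+N-2$. Choose $b\notin S$ between $s_1$ and $s_n$, and put $d=s_n+1$, $R=S\setminus\{s_1,s_n\}$. Then $v_Sv_{Rbd}\ge v_{Rs_1b}v_{Rs_nd}$ by \eqref{pl}. Each set on the right has a smaller diameter than $S$, or the same diameter and a shorter initial run of consecutive integers. So $v_S>0$ by induction.

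It follows that $W\to\infty$ at $\partial\Gr_+$. By \eqref{poly}, the density of $e^{-\kappa W}\varpi$ with respect to $dV$, extended by zero, is smooth on the compact manifold $\Gr$. The same is true after multiplication by any polynomial in the ratios $v_S/v_{I_j}$. This justifies all integrations by parts below.

\textit{Step 3: invariance.} The Jacobian of $g\in GL_N$ with respect to $dV$ is $|\det g|^n(|v|/|(\wedge^ng)v|)^N$. Each $k$ lies in $n$ of the sets $I_j$, and $X$ has trace zero on $\CC^N$. Hence $\operatorname{div}_\varpi D_k=0$ and $\operatorname{div}_\varpi X=-W$. Taking adjoints with respect to $\varpi$ and using \eqref{dw} and \eqref{xw},
\[ e^{\kappa W}\mathcal G^*e^{-\kappa W}=\kappa^2XW+\kappa W+\frac{\kappa^2}2\sum_k(D_kW)^2-\frac\kappa2\sum_kD_k^2W=0. \]
The semigroup preserves $C^\infty(\Gr)$, so the measure is invariant.

\textit{Step 4: growth.} By It\^o's formula, $\frac1N\sum_j\log(A_tv)_{I_j}$ is a Brownian motion plus a term with drift $\sigma^2(\kappa W-nN/2)$. By \eqref{poly}, it differs from $\log|A_tv|$ and from $\log\la\psi,A_tv\ra$ by integrable functions of the stationary process on $\Gr_+$. Finally $\EE W=-Z'/Z$.
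\end{proof}

The next formula is a form of the Hori--Vafa formula in mirror symmetry \cite{GI}, and \eqref{ode} below is the quantum differential equation of \cite{MR}. We give a direct proof.

\begin{proposition}\label{prop:mb}
The integral
\[ \mathcal I(\kappa)=\int_{(1+\iota\RR)^n}\prod_{j<k}(a_k-a_j)\prod_{j=1}^n\Gamma(a_j)^N\kappa^{-Na_j}e^{-\iota\pi\ell_ja_j}\,da_j \]
equals $Z(\kappa)$ times a constant that depends only on $n$ and $N$.
\end{proposition}

\begin{proof}
\textit{Step 1.} Write $[f]=\int_{\Gr_+}fe^{-\kappa W}\varpi$. Let $j_0=N-n+1$, $I=I_{j_0}$, $f_S=v_S/v_I$ and $m_S(\kappa)=[f_S]$, so that $m_I=Z$. Fix $S$ and put $\epsilon_k=1_S(k)-1_I(k)$. Then $D_kf_S=\epsilon_kf_S$. By \eqref{dw}, integration by parts gives $\epsilon_km_S=\kappa[(b_{k+1}-b_k)f_S]$. Therefore
\[ \kappa[b_jf_S]=\kappa[b_1f_S]+m_S\sum_{k<j}\epsilon_k. \]
The identity $[\mathcal Gf_S]=0$ reads $\kappa(Xm)_S-\kappa[b_{j_0}f_S]+\frac12m_S\sum_k\epsilon_k^2=0$. Since $\frac12\sum_k\epsilon_k^2=|S\setminus I|=\sum_{k<j_0}\epsilon_k$, this means $[b_1f_S]=(Xm)_S$. Summing the last display over $j$,
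\[ -\kappa m_S'=\kappa[Wf_S]=N\kappa(Xm)_S+m_S\sum_k(N-k)\epsilon_k. \]
So $p=\kappa^{-n(n-1)/2}m$ solves, on $\wedge^n\CC^N$,
\begin{equation}\label{ode}
-p'=(NX+H/\kappa)p,\qquad H=\sum_k(N-k)D_k.
\end{equation}

\textit{Step 2.} Call a solution of \eqref{ode} \emph{fast} if $|p(\kappa)|\le e^{-NE\kappa+o(\kappa)}$ as $\kappa\to\infty$. The solution of Step 1 is fast, because it is positive and $\la\psi,p\ra'\le-NE\la\psi,p\ra$.

Fast solutions are unique up to a scalar. To see this, write $p=\alpha\psi+p^\perp$ with $p^\perp\perp\psi$, and choose $\delta>0$ with $\Re E_\sL\le E-\delta$ for $\sL\ne\sL_0$. The matrix $X$ is normal, so for $\kappa\geq\kappa_0$, with $\kappa_0$ large,
\[ (|p^\perp|^2-|\alpha|^2)'\ge-2N(E-\delta/2)(|p^\perp|^2-|\alpha|^2). \]
Thus a nonzero solution with $\alpha(\kappa_0)=0$ is not fast.

\textit{Step 3.} For $\Re\kappa>0$, Mellin inversion gives
\[ G(\kappa):=\frac1{2\pi\iota}\int_{1+\iota\RR}\Gamma(a)^N\kappa^{-Na}\,da=\int_{\RR_+^{N-1}}e^{-\kappa(x_1+\dots+x_N)}\prod_{j<N}\frac{dx_j}{x_j},\qquad x_N=\frac1{x_1\cdots x_{N-1}}. \]
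Let $\mathsf d=-\frac\kappa N\partial_\kappa$. The first expression shows that $\mathsf d^NG=\kappa^NG$. For $\ell\in\sL_0$, the function $G_\ell(\kappa)=G(\kappa e^{\iota\pi\ell/N})$ therefore satisfies $\mathsf d^NG_\ell=(-1)^{n-1}\kappa^NG_\ell$. It follows that $g^\ell_k=\kappa^{-(N-k)}\mathsf d^{N-k}G_\ell$, $1\le k\le N$, solves \eqref{ode} on $\CC^N$. Since $\sum_jx_j\ge N$, the second expression shows that $|g^\ell|\le e^{-N\kappa\cos(\pi\ell/N)+o(\kappa)}$.

Hence $\wedge_{\ell\in\sL_0}g^\ell$ is a fast solution, and so a multiple of $p$. Comparing the coordinates indexed by $I$, we see that $\det[\mathsf d^{k-1}G_{\ell_j}]_{j,k\le n}$ is a multiple of $Z$. By multilinearity and Vandermonde's formula, this determinant is $(2\pi\iota)^{-n}\mathcal I$.
\end{proof}

Define
\[ F(\zeta)=n\zeta^2-\frac{\pi^2n(n^2-1)}3-\frac{n^2\sigma^2}2-\frac{n\sigma^4}{48}. \]

\begin{proposition}\label{prop:asym}
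Let $s\in\RR$, $r=2N^2e^{-s/N}$ and $\kappa=r/(\sigma^2N)$. As $N\to\infty$,
\[ F_N(s):=n(2Ns-2N^2)+\sigma^2\Big(-\frac{\kappa Z'(\kappa)}{Z(\kappa)}-\frac{nN}2\Big)\longrightarrow F(s). \]
\end{proposition}

\begin{proof}
Let $\Psi=\Gamma'/\Gamma$ and $\varrho=\lim N/\kappa=\sigma^2/2$. Define $a_*$ by $\Psi(a_*)=\log\kappa$. By Stirling's series,
\[ a_*=\kappa+\tfrac12-\tfrac1{24\kappa}+O(\kappa^{-2}),\qquad\Psi'(a_*)\sim\kappa^{-1},\qquad\Psi''(a_*)\sim-\kappa^{-2}. \]
Also $|\Psi''(a_*+\iota y)|\le C\kappa^{-2}$ and $|\Psi'''(a_*+\iota y)|\le C\kappa^{-3}$ for $y\in\RR$. Move the contours to $a_j=a_*+\iota y_j$. Since $\sum_j\ell_j=0$, the integrand of $\mathcal I$ is proportional to
\[ \prod_{j<k}(y_k-y_j)\,e^{\pi\ell\cdot y}\prod_j\Big(\frac{\Gamma(a_*+\iota y_j)}{\Gamma(a_*)\kappa^{\iota y_j}}\Big)^N. \]
Each factor of the last product tends to $e^{-\varrho y_j^2/2}$. It is bounded in modulus by $e^{-c\min(y_j^2,N|y_j|)}$, because $|\Gamma(a+\iota y)/\Gamma(a)|^{-2}=\prod_{k\ge0}(1+y^2/(a+k)^2)$. So dominated convergence applies, also with polynomial weights. The Vandermonde polynomial is harmonic and homogeneous, so the integral converges to
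\[ J(\varrho)=\int_{\RR^n}\prod_{j<k}(y_k-y_j)\,e^{\pi\ell\cdot y-\varrho|y|^2/2}\,dy=c_n\varrho^{-n^2/2}e^{\pi^2|\ell|^2/(2\varrho)},\qquad c_n>0. \]
In particular, the constant in Proposition~\ref{prop:mb} is nonzero for large $N$. Denote by $\la\cdot\ra$ the average with respect to the normalized complex integrand. Then
\[ -\frac{\kappa Z'}Z=Nna_*+N\iota\Big\la\sum_jy_j\Big\ra,\qquad\la|y|^2\ra\longrightarrow-2\frac{J'(\varrho)}{J(\varrho)}=\frac{n^2}\varrho+\frac{\pi^2|\ell|^2}{\varrho^2}. \]
The factor $\prod_{j<k}(y_k-y_j)e^{\pi\ell\cdot y}$ is invariant under a common translation of the $y_j$. Integrating by parts in that direction,
\[ 0=\Big\la\sum_j\big(\Psi(a_*+\iota y_j)-\Psi(a_*)\big)\Big\ra=\iota\Psi'(a_*)\Big\la\sum_jy_j\Big\ra-\frac12\Psi''(a_*)\la|y|^2\ra+O(N^{-3}). \]
Hence $\sigma^2N\iota\la\sum_jy_j\ra\to-\varrho^2\lim\la|y|^2\ra=-n^2\sigma^2/2-\pi^2|\ell|^2$, where $|\ell|^2=n(n^2-1)/3$. To conclude, note that $\sigma^2Nna_*=nr+n\sigma^2N/2-n\sigma^4/48+o(1)$ and $r=2N^2-2Ns+s^2+o(1)$.
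\end{proof}

\section{The continuum limit}

We keep $n$ fixed and write $\theta=\zeta+\iota\pi(n-1)$. Let $\mathcal H\simeq L^2(0,1)$ be the space of functions with $f(x+1)=(-1)^{n-1}f(x)$. Multiplication by $e^{\iota\pi(n-1)x}$ turns \eqref{twist} into $\partial_tu=(\partial_x+\zeta)^2u+\sigma u\xi$ on $\mathcal H$. We denote its solution map by $\phi_t(\zeta)$, and put $\Phi_t=\wedge^n\phi_t$.

Let $N$ run through the powers of two. Embed $\CC^N$ in $\mathcal H$ by $e_j=\sqrt N1_{[(j-1)/N,j/N)}$, and let $\pi_N$ be the orthogonal projection. In \eqref{oy} take
\[ r=2N^2e^{-\zeta/N},\qquad B_j(t)=\sqrt N\int_0^t\!\!\int_{(j-1)/N}^{j/N}\xi(u,x-2Nu)\,dx\,du. \]
For $t\in\NN$ set $\phi_t^N(\zeta)=e^{(2N\zeta-2N^2)t}U_t\pi_N$ and $\Phi^N_t=\wedge^n\phi^N_t$. Convergence results like the following one are known on the line \cite{Nic}.

\begin{lemma}\label{lem:conv}
For $t\in\NN$, $\phi_t$ has a version that is an entire function of $\zeta$ with values in the Hilbert--Schmidt operators. For all $p<\infty$ and $R>0$ we have $\sup_{|\zeta|\le R}\|\phi_t^N-\phi_t\|_{\mathrm{HS}}\to0$ in $L^p(\PP)$, and $\sup_{|\zeta|\le R}\|\phi_t\|_{\mathrm{HS}}\in L^p(\PP)$. Moreover $\EE[\mathcal E(g)\Phi_1]=\wedge^n\EE[\mathcal E(g)\phi_1]$ for bounded $g$.
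\end{lemma}

\begin{proof}
For real $t\geq0$, evaluate $e^{(2N\zeta-2N^2)t}U_t\pi_Nf$ at $x+2Nt$. At integer times this shift is trivial. The shifted function solves the mild form of the equation for $\phi_tf$, with the free kernel $p_{t-u}(x,y)=\sum_\ell e^{(t-u)(\zeta+\iota\pi\ell)^2+\iota\pi\ell(x-y)}$ replaced by
\[ p^N_{u,t}(x,y)=\sum_{-N<\ell\le N}e^{(t-u)(re^{-\iota\pi\ell/N}+2N\zeta-2N^2)}\chi_\ell(x+2Nt)\overline{\chi_\ell(y+2Nu)}. \]
Both sums are over $\ell\equiv n-1$ modulo $2$. As a step function, $\chi_\ell(x)=e^{\iota\pi\ell x}(1+O(|\ell|/N))$. With $z=\zeta+\iota\pi\ell$,
\[ re^{-\iota\pi\ell/N}+2N\zeta-2N^2+2N\iota\pi\ell=2N^2(e^{-z/N}-1+z/N)\longrightarrow z^2. \]
The real part of this quantity is at most $C-c\ell^2$, locally uniformly in $\zeta$. So for $u<t$ the kernels converge uniformly, and $\sup_y\int|p^N_{u,t}(x,y)|^2dx\le C(t-u)^{-1/2}$ on bounded time intervals.

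Consequently the $k$-th chaos of $\phi_t^N$ has squared norm at most $C^{k+1}/\Gamma(\frac{k+1}2)$ in $L^2(\PP;\mathrm{HS})$. It converges to the $k$-th chaos of $\phi_t$ by dominated convergence. Hypercontractivity gives convergence in $L^p(\PP;\mathrm{HS})$ for each $\zeta$, with locally uniform bounds. Each $\phi_t^N$ is entire, so Cauchy's formula makes the convergence locally uniform.

Finally, by Girsanov's theorem $\EE[\mathcal E(g)U_t]$ solves a linear ODE. Since $A_t$ also solves \eqref{oy}, $\EE[\mathcal E(g)A_t]$ solves the $n$-th exterior power of that ODE. So the last identity holds for $\phi^N$, and it passes to the limit.
\end{proof}

Lyapunov exponents are in general only semicontinuous. The next estimate is what allows us to exchange the limits in $N$ and $t$.

\begin{lemma}\label{lem:har}
Let $\zeta=s\in\RR$. There are $t_0\in\NN$ and $C$ such that, for all large $N$, all integers $t\ge2t_0$, and all nonzero $v,w\in\wedge^n\RR^N$ with nonnegative coordinates,
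\begin{equation}\label{har}
\EE\,\frac{\|\Phi^N_t\|}{\la w,\Phi_t^Nv\ra}\le\frac C{\la\psi,v\ra\la\psi,w\ra}.
\end{equation}
Moreover $\limsup_N\EE\|\Phi_t^N\|^{-1}<\infty$ for each $t\in t_0\NN$.
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $N$. Let $Y$ be the Markov chain on $n$-sets that jumps along $S\to S'$ at rate $r\psi_{S'}/\psi_S$. Denote its expectation by $\mathbf E$ and its transition probabilities by $P_t(S,S')=e^{-rEt}(e^{rtX})_{S'S}\psi_{S'}/\psi_S$.

\textit{Step 1: mixing.} Let $\|\sL\|=1\vee\max_{\ell\in\sL}|\ell|$. Up to a phase, $\chi_\sL(S)/\psi_S$ is a character of $U(n)$. Weyl's dimension formula therefore gives $|\chi_\sL(S)|\le\|\sL\|^{n^2}\psi_S$. For $\sL\ne\sL_0$ we have $\|\sL\|\ge n+1$, and so
\[ r(E-\Re E_\sL)\ge r\Big(\cos\frac{\pi(n-1)}N-\cos\frac{\pi\|\sL\|}N\Big)\ge c\|\sL\|^2. \]
By the spectral expansion, $|P_t(S,S')/\psi_{S'}^2-1|\le\sum_{\sL\ne\sL_0}\|\sL\|^{2n^2}e^{-ct\|\sL\|^2}$. Choose $t_0\in\NN$ so that this is at most $1/2$ for $t\ge t_0/2$.

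\textit{Step 2: overlaps.} Let $2n\le|k|\le N/2$. Multiplication by $\sum_{j\in S}e^{2\pi\iota kj/N}$ sends $\chi_{\sL_0}$ to a signed sum of $n$ vectors $\chi_\sL$, each obtained by replacing one $\ell$ by $\ell+2k$ modulo $2N$. Each has $|k|\le\|\sL\|\le3|k|$. Also $\chi_\sL/\psi$ is an eigenfunction of $P_t$ with eigenvalue $e^{-rt(E-\overline{E_\sL})}$. So for every starting point,
\[ \Big|\mathbf E\sum_{j\in Y_t}e^{2\pi\iota kj/N}\Big|\le C|k|^{n^2}e^{-ctk^2}. \]
The left side is also at most $n$, for every $k$. Use the trivial bound for $|k|\le2n\vee t^{-3/4}$ and the displayed one otherwise. Fourier inversion gives $N\,\mathbf P(j\in Y_t)\le Ct^{-3/4}$ for $t\le t_0$.

For two independent copies $Y,Y'$ let $O_t=\sigma^2N\int_0^t|Y_u\cap Y_u'|\,du$. Then $\mathbf EO_t\le Ct^{1/4}$, uniformly in the starting points. Khasminskii's lemma yields $\mathbf Ee^{pO_{t_0}}\le C_p$ for every $p$.

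The same bound holds for two independent bridges from $S$ to $S'$ in time $t_0$. Indeed, by Step 1 the first half of a bridge has density at most $3$ with respect to the law of $Y$. The reversed second half has density at most $3$ with respect to the reversed chain, which is the mirror image of $Y$. The Cauchy--Schwarz inequality combines the two halves.

\textit{Step 3: moments.} Put $\mathcal Z(S,S')=e^{-rEt_0}(A_{t_0})_{S'S}/(\psi_S\psi_{S'})$. By the Feynman--Kac formula and Step 1, $\mathcal Z$ is within a factor $2$ of
\[ \bar{\mathcal Z}=\mathbf E^{\rm br}[\mathsf e(Y)],\qquad\mathsf e(Y)=\exp\Big(\sigma\sqrt N\int_0^{t_0}\sum_{j\in Y_u}dB_j(u)-\frac{n\sigma^2Nt_0}2\Big), \]
where $\mathbf E^{\rm br}$ refers to the bridge. We have $\EE\bar{\mathcal Z}=1$ and $\EE\bar{\mathcal Z}^2=\mathbf E^{\rm br}e^{O_{t_0}}\le C$.

For negative moments we use Talagrand's concentration argument, as in \cite{MF}. The variable $\mathcal O=\mathbf E^{\rm br}[O_{t_0}\mathsf e(Y)\mathsf e(Y')]$ has mean $\mathbf E^{\rm br}[O_{t_0}e^{O_{t_0}}]\le C$. By the Paley--Zygmund and Markov inequalities, the event $\{\bar{\mathcal Z}\ge1/2,\ \mathcal O\le C'\}$ has probability at least $c$ for a suitable $C'$. For a Cameron--Martin shift $g$, Jensen's inequality gives
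\[ \log\bar{\mathcal Z}(B+g)\ge\log\bar{\mathcal Z}(B)-\|g\|\sqrt{\mathcal O(B)}/\bar{\mathcal Z}(B). \]
Gaussian isoperimetry now implies $\PP(\bar{\mathcal Z}<\frac12e^{-Cu})\le Ce^{-u^2/4}$ for $u\geq0$. Thus
\begin{equation}\label{mom}
\sup_{S,S'}\EE\big[\mathcal Z(S,S')^2+\mathcal Z(S,S')^{-2}\big]\le C.
\end{equation}

\textit{Step 4.} Let $A'$ be the propagator on $[t_0,t-t_0]$. Put $\mathfrak m=\la\psi,A'\psi\ra$, and define the probability measure $\nu(S_1,S_2)=\psi_{S_2}A'_{S_2S_1}\psi_{S_1}/\mathfrak m$. Then
\[ (A_t)_{S'S}=e^{2rEt_0}\mathfrak m\,\psi_S\psi_{S'}\mathcal R(S,S'),\qquad\mathcal R(S,S')=\sum_{S_1,S_2}\nu(S_1,S_2)\mathcal Z(S,S_1)\mathcal Z'(S_2,S'), \]
where $\mathcal Z'$ is the copy of $\mathcal Z$ on $[t-t_0,t]$. The variables $\nu,\mathcal Z,\mathcal Z'$ are independent, so $\EE\mathcal R^{\pm2}\le C$ by Jensen's inequality and \eqref{mom}. Bounding $\|A_t\|$ by the Hilbert--Schmidt norm, we get
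\[ \frac{\|A_t\|}{\la w,A_tv\ra}\le\frac{\big(\sum\psi_S^2\psi_{S'}^2\mathcal R(S,S')^2\big)^{1/2}}{\sum v_S\psi_S\,w_{S'}\psi_{S'}\,\mathcal R(S,S')}. \]
The Cauchy--Schwarz and Jensen inequalities give \eqref{har}.

Similarly, $e^{-krEt_0}\la\psi,A_{kt_0}\psi\ra$ is an average of products of $k$ independent copies of $\mathcal Z$. Its inverse therefore has mean at most $C^k$. Since $rE+n(2Ns-2N^2)$ is bounded, the last claim follows.
\end{proof}

\begin{proposition}\label{prop:real}
For $s\in\RR$ we have $\Lambda_n(s+\iota\pi(n-1))=F(s)$.
\end{proposition}

\begin{proof}
Let $v$ be as in Proposition~\ref{prop:inv}, normalized by $\la\psi,v\ra=1$, and let $t\geq2t_0$ be a multiple of $t_0$. That proposition gives $\EE\log\|\Phi^N_t\|\ge tF_N(s)$ and $\EE\log\la\psi,\Phi_t^Nv\ra=tF_N(s)$. Apply \eqref{har} with $w=\psi$, conditionally on $v$. By Jensen's inequality,
\[ tF_N(s)\le\EE\log\|\Phi_t^N\|\le tF_N(s)+C, \]
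with $C$ independent of $N$ and $t$. For fixed $t$ the variables $\log\|\Phi_t^N\|$ are uniformly integrable, by Lemmas~\ref{lem:conv} and \ref{lem:har}. Letting $N\to\infty$ and using Proposition~\ref{prop:asym}, we obtain $0\le\EE\log\|\Phi_t\|-tF(s)\le C$. Now divide by $t$ and let $t\to\infty$.
\end{proof}

\section{Complex twists}\label{sec:cx}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Fix $n$. Let $\tilde\Phi_t(\zeta)=\wedge^n(e^{\zeta x}\phi_t(\zeta)e^{-\zeta x})$, where $e^{\pm\zeta x}$ act by multiplication on $L^2(0,1)$. This cocycle is conjugate to $\Phi_t(\zeta)$, so it has the same top exponent $\Lambda(\zeta)=\Lambda_n(\zeta+\iota\pi(n-1))$.

Let $\mathcal V_m$ be the finite orthogonal family of vectors $1_{J_1}\wedge\dots\wedge1_{J_n}$, where $J_1<\dots<J_n$ are dyadic intervals of length $2^{-m}$. The countable set $\mathcal V=\bigcup_m\mathcal V_m$ spans a dense subspace of $\wedge^n\mathcal H$. For $v,w\in\mathcal V$ and $t\in\NN$, consider the entire function
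\[ M_t(\zeta)=\la w,\tilde\Phi_t(\zeta)v\ra \]
on the strip $\Sigma=\{|\Im\zeta|<\pi\}$. Define $M_t^N$ in the same way from $\phi^N_t$, with $e^{\zeta x}$ replaced by $G_N=\diag(e^{\zeta j/N})$. By Lemma~\ref{lem:conv}, $M_t^N\to M_t$ locally uniformly, almost surely along a subsequence.

\textit{Step 1: $M_t$ has no zeros in $\Sigma$, or vanishes identically.} The matrix $\tilde U=G_NUG_N^{-1}$ solves \eqref{oy} with $rX$ replaced by $2N^2\mathsf S$. Here $\mathsf S$ is the shift $(\mathsf Sf)_j=f_{j-1}$, acting on sequences with $f_{j-N}=qf_j$, where $q=(-1)^{n-1}e^{-\zeta}$. Let $\mathsf D_t=\diag(e^{\sigma\sqrt NB_j(t)-\sigma^2Nt/2})$. Then $V_t=\mathsf D_t^{-1}\tilde U_t$ solves $\dot V=2N^2\mathsf D_t^{-1}\mathsf S\mathsf D_tV$.

By Euler's scheme, $\tilde U_t$ is a limit, locally uniform in $q$, of finite products of $N$-periodic bi-infinite bidiagonal matrices with nonnegative entries. Such products are banded and totally nonnegative. Now sum their columns and rows over the periodically repeated blocks that define $v$ and $w$. The result is $n$-periodic, banded and totally nonnegative. So, up to a nonvanishing factor, $M_t^N$ is a locally uniform limit of determinants of the kind in Lemma~\ref{lem:zeros}. On $\Sigma$ the number $(-1)^nq=-e^{-\zeta}$ is never positive. Two applications of Hurwitz's theorem prove the claim.

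\textit{Step 2: the real axis.} Let $s\in\RR$. The vectors $(\wedge^nG_N^{-1})v$ and $(\wedge^nG_N)w$ have nonnegative coordinates. By \eqref{psi}, their scalar products with $\psi$ are Riemann sums with positive limits. So $M_t(s)\ge0$, and \eqref{har} with Fatou's lemma gives
\[ \sup_{t\ge2t_0}\EE\big[\|\Phi_t(s)\|/M_t(s)\big]<\infty. \]
Also $M_t(s)\le C\|\Phi_t(s)\|$. By the Borel--Cantelli lemma and Proposition~\ref{prop:real}, $t^{-1}\log M_t(s)\to F(s)$ almost surely.

\textit{Step 3: the strip.} By Steps 1 and 2, for large $t$ the function $t^{-1}\log M_t$ has a holomorphic branch on $\Sigma$ that is real on $\RR$. Its real part is bounded above on compact sets, uniformly in $t$. This follows from submultiplicativity, Lemma~\ref{lem:conv} and the law of large numbers. The functions converge to $F$ at every rational point. By the Borel--Carath\'eodory inequality and Vitali's theorem, they converge to $F$ on $\Sigma$. Thus almost surely
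\begin{equation}\label{coef}
\lim_{t\to\infty}\frac1t\log|\la w,\tilde\Phi_t(\zeta)v\ra|=\Re F(\zeta)\qquad\text{for all }v,w\in\mathcal V,\ \zeta\in\Sigma.
\end{equation}

\textit{Step 4: from coefficients to norms.} Fix $\zeta\in\Sigma$. By \eqref{coef}, $\Lambda(\zeta)\ge\Re F(\zeta)>-\infty$. By fact (c), almost surely there is $v\in\mathcal V$ such that $v_t=\tilde\Phi_tv$ satisfies $t^{-1}\log|v_t|\to\Lambda(\zeta)$. Let $\Pi_m$ be the orthogonal projection on the span of $\mathcal V_m$. Since $\tilde\Phi_1$ is compact, $\|\tilde\Phi_1(1-\Pi_m)\|\to0$. So there are $m$ and $\delta>0$ with
\[ \EE\log\big(\delta\|\tilde\Phi_1\|+\|\tilde\Phi_1(1-\Pi_m)\|\big)<\Lambda(\zeta). \]
If $|\Pi_mv_t|\le\delta|v_t|$ held for all large $t$, the law of large numbers would bound the growth rate of $v_t$ by this expectation. Hence $|\Pi_mv_t|>\delta|v_t|$ infinitely often. As $\mathcal V_m$ is finite, \eqref{coef} gives $\Lambda(\zeta)=\Re F(\zeta)$.

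\textit{Step 5: all $\theta$.} For $\zeta\in\Sigma$, the $n$ largest of the numbers $\Re(\zeta+\iota\pi\ell)^2$, with $\ell\equiv n-1$ modulo $2$, are those with $\ell\in\sL_0$. Their sum is $\Re(n\zeta^2)-\pi^2n(n^2-1)/3$. Moreover $\Lambda_n$ is $2\pi\iota$-periodic, since $\varphi^{\theta+2\pi\iota}$ is unitarily conjugate to $\varphi^\theta$. We have thus proved
\begin{equation}\label{final}
\Lambda_n(\theta)=\sum_{k\le n}\mu_k(\theta)-\frac{n^2\sigma^2}2-\frac{n\sigma^4}{48}
\end{equation}
outside a countable union of lines.

As usual for holomorphic cocycles, $\Lambda_n$ is subharmonic on $\CC$: it is the decreasing limit of the subharmonic functions $2^{-k}\EE\log\|{\wedge^n}\varphi^\theta_{2^k}\|$. So at every point it is the limit of its averages over small discs. The right side of \eqref{final} is continuous, hence \eqref{final} holds for all $\theta$. Taking differences in $n$ completes the proof.
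\end{proof}

\appendix
\section{Zeros of totally nonnegative symbols}

The following is a block version of a classical fact about P\'olya frequency sequences, and the proof by counting sign changes follows Schoenberg's idea. Related statements for loop groups are in \cite{LP}.

\begin{lemma}\label{lem:zeros}
Let $\mathsf A=(\mathsf A_{ij})_{i,j\in\ZZ}$ be banded and totally nonnegative, with $\mathsf A_{i+n,j+n}=\mathsf A_{ij}$. For $q\in\CC\setminus\{0\}$, let $A(q)$ be its restriction to the $n$-dimensional space of sequences with $f_{j-n}=qf_j$. If $\det A$ does not vanish identically, then each of its zeros satisfies $(-1)^nq>0$.
\end{lemma}

\begin{proof}
We first recall a fact from \cite[Chapter V]{GKr}. Let $\mathsf B$ be a totally nonnegative matrix with $k$ linearly independent rows. Then a real vector $x\in\ker\mathsf B$ without zero entries changes sign at least $k$ times. To see this, put $\mathsf G=(e^{-(i-j)^2/\ve})$ and replace $(\mathsf B,x)$ by $(\mathsf B\mathsf G,\mathsf G^{-1}x)$. For small $\ve$ this keeps the signs of $x$ and makes all maximal minors positive. If $x$ had fewer than $k$ sign changes, we could split the columns into $k$ consecutive blocks on which $x$ has constant sign. The block sums with weights $|x_j|$ would form a singular matrix with positive determinant.

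The rows of $\mathsf A$ are linearly independent, because a finite relation between them would give a left null vector of $A(q)$ for all but finitely many $q$. Now suppose that $\mathsf Af=0$, with $f\ne0$ and $f_{j-n}=qf_j$. Replace $\mathsf A$ by $\mathsf A(1+\ve\mathsf S)$, and $f_j$ by $\sum_{k\ge0}(-\ve)^kf_{j-k}$. For small $\ve>0$ this preserves the hypotheses, and no entry of $f$ vanishes.

The rows $1,\dots,nm$ are supported in $nm+O(1)$ consecutive columns. For almost every $\alpha$, the real sequence $\Re(e^{\iota\alpha}f)$ has no zero entries and lies in the kernel. So it changes sign at least $nm$ times on these columns. For $\alpha$ uniform in $[0,\pi]$, a sign change between $j-1$ and $j$ has probability $|\arg(f_j/f_{j-1})|/\pi\le1$, which is $n$-periodic in $j$. Averaging over $\alpha$ and letting $m\to\infty$, we see that each of these probabilities equals $1$. So all ratios $f_j/f_{j-1}$ are negative, and $(-1)^nq>0$.
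\end{proof}

\end{document}
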